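\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}
\newcommand{\de}{\mathop{}\!\mathrm{d}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\HK}{HK}
\DeclareMathOperator{\MSE}{MSE}

\begin{document}

\title[The optimal number of sensors]{The optimal number of sensors for sparse inverse problems in spaces of measures}
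\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how many linear measurements total variation minimization needs to recover every nonnegative combination of $s$ point sources on a $d$-dimensional domain. The sensors are designed before the source is known, and no separation is assumed. The answer is $2s(d+1)$: this many sensors suffice on every compact, piecewise smooth domain of dimension $d$, and on some of these domains no reconstruction method, convex or not, succeeds with fewer.

By a second construction, $(2s+1)d+(s+1)^2$ sensors give every such source on a smooth domain a non-degenerate dual certificate and an invertible Fisher information matrix. It follows that the least dimension in Perles' problem on $s$-neighborly embeddings of $d$-manifolds is $(2+o(1))sd$ for $1\ll s\ll d$. This holds for $\R^d$ and all closed manifolds if $d$ is a power of two, and for the worst closed manifold in every dimension. Finally, we find the optimal order of the number of sensors for signed sources.
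\end{abstract}

\maketitle

\section{Introduction}

Locating finitely many point sources from a few indirect readings is a basic task in microscopy, acoustics and the detection of contaminants. The sources are encoded by a measure $\mu^\dagger=\sum_{a=1}^s q_a\delta_{y_a}$ on a compact set $\Omega$, and an array of $N$ sensors with response functions $k_1,\dots,k_N\in\mathcal C(\Omega)$ returns the vector $K\mu^\dagger$, where
\begin{equation}\label{eq:K}
K\mu=\Big(\int_\Omega k_1\de\mu;\dots;\int_\Omega k_N\de\mu\Big).
\end{equation}
Fitting positions and amplitudes to these data is a nonconvex problem. It is therefore commonly replaced by the convex \emph{minimum norm problem} over all signed Radon measures,
\begin{equation}\label{eq:P0}
\min_{\mu\in\M(\Omega)}\norm{\mu}\quad\text{subject to}\quad K\mu=K\mu^\dagger,\tag{$\mathcal P_0$}
\end{equation}
or, for noisy data, by its Tikhonov regularization; see \cite{CFG,DP}.

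Huynh, Pieper and Walter \cite{HPW} proposed to compare sensor arrays through an explicit bound on the reconstruction error. Their criterion is evaluated at the unknown source. It presupposes that, for this source, the array admits a non-degenerate dual certificate and an invertible Fisher information matrix. Both properties depend on the array, and one of their experiments shows an array for which \eqref{eq:P0} returns the wrong measure. Since sensors are installed before the source is known, this raises a more basic question: \emph{how many sensors are needed if the convex approach is to work for all sources at once?} We answer it in the setting where the response functions $k_j$ can be designed freely.

\subsection{Identifiability of sparse measures}
Any reconstruction method needs $K$ to be injective on the sources under consideration. For signed measures with $s$ atoms, this means that $(k_1,\dots,k_N)$ is a \emph{$2s$-regular map}: it sends any $2s$ distinct points to linearly independent vectors. Such maps have been studied since Borsuk \cite{Borsuk}. On a $d$-dimensional domain, $2s(d+1)$ generic functions suffice \cite{Bolt}, see also \cite{Amir}, and this number is optimal among $d$-dimensional polyhedra \cite{Bogatyi}. Lower bounds for $\R^d$ were proved in \cite{BRS,Chisholm}. Injectivity, however, says nothing about \eqref{eq:P0}, where $\mu^\dagger$ competes with measures of arbitrary support.

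\subsection{Convex recovery without separation}
Sources of opposite sign can be recovered by \eqref{eq:P0} only if they are separated. For nonnegative sources this is unnecessary. On a finite set or an interval, $2s+1$ moments suffice; see \cite{DT,dCG,SRR}. These results rest on Chebyshev systems, which do not exist in higher dimensions. There, tensor product kernels give recovery from $(2s+1)^d$ samples \cite{EBT,KR}.

The corresponding question for dual certificates is an old problem in convex geometry. An embedding of a manifold in $\R^N$ is \emph{$s$-neighborly} if any $s$ of its points are exactly the points of contact with some supporting hyperplane. In the 1970s Perles asked for the least possible $N$ for $d$-dimensional manifolds; see \cite{Vas,KW}. Kalai and Wigderson \cite{KW} proved the upper bound $2s(s-1)d$. For $d$ a power of two, Vassiliev \cite{Vas} proved a lower bound of about $2sd$ for embeddings that remain neighborly under perturbation. We know of no published upper bound that is linear in $s$ for $d\ge2$, either for Perles' problem or for \eqref{eq:P0}.

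\subsection{Contribution}
Let $N_{\rm cvx}(s,d)$ be the least $N$ such that every compact, piecewise smooth domain of dimension $d$ carries $N$ sensors for which \eqref{eq:P0} recovers all nonnegative measures with at most $s$ atoms. Define $N_{\rm id}(s,d)$ in the same way, but ask only that $K$ be injective on these measures. Our main result is
\begin{equation}\label{eq:main}
N_{\rm cvx}(s,d)=N_{\rm id}(s,d)=2s(d+1)\qquad\text{for all } s,d\ge1;
\end{equation}
see Theorems~\ref{thm:recovery} and~\ref{thm:optimal}. In this sense convex relaxation costs no additional sensor. The extremal domains are polyhedra. On domains with interior in $\R^d$, our count is optimal within a factor of two, and within a factor $1+o(1)$ if $s,d\to\infty$ with $d$ a power of two.

The sensors are moments of $d+1$ \emph{weighted} one-dimensional projections $(h_i)_\#(w_i\mu)$. Positivity confines every competitor of $\mu^\dagger$ to a finite set. A count of parameters then shows that, for generic polynomials $h_i$ and $w_i$, the projections determine a measure on this set.

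This design need not satisfy the two hypotheses from \cite{HPW}. In Theorem~\ref{thm:certificate} we show by a different construction that
\begin{equation}\label{eq:second}
N=(2s+1)d+(s+1)^2
\end{equation}
sensors give every nonnegative source with at most $s$ atoms a non-degenerate dual certificate and an invertible Fisher information matrix. For $1\ll s\ll d$ this agrees with \eqref{eq:main} to leading order. It also identifies the leading term $2sd$ in Perles' problem in this range; see Corollary~\ref{cor:perles}.

Finally, consider signed sources in $[0,1]^d$ whose atoms of opposite sign are at least $\Delta$ apart. For fixed $d$, the optimal number of sensors for \eqref{eq:P0} is of order
\[
s\log\big(e+\Delta^{-d}/s\big);
\]
see Theorem~\ref{thm:signed}. Hence, for signed sources, convex relaxation does have a cost, and it is exactly this logarithm.

\subsection{Further related work}
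\subsubsection*{Projections and superpositions}
Composing the moment curve with several real-valued functions is the continuous hashing idea of \cite{KW}. No bounded number of linear projections determines all finite point sets; see \cite{MPS}. In contrast, $2d+1$ nonlinear projections determine every measure, by the dual form of the Kolmogorov--Ostrand superposition theorem \cite{Ostrand,Sternfeld}. Our weights reduce $2d+1$ to $d+1$ for finitely supported measures, which is what makes \eqref{eq:main} exact.

\subsubsection*{Low-rank matrices}
The proof of \eqref{eq:second} controls the signature of a symmetric matrix by Vandermonde conditions on its antidiagonals. This device comes from quantum information theory \cite{CMW,Chen}. We keep only the first half of the antidiagonals and apply the resulting quadratic forms to generic polynomials.

\subsubsection*{Compressed sensing}
Random sensors recover a fixed, fully separated signed source with high probability from $s$ times a polylogarithmic number of measurements \cite{TBSR,PKP}. Our designs work for all sources simultaneously. For signed sources we combine them with the sharp discrete bounds in \cite{FR}.

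\subsection*{Organization of the paper}
Section~\ref{sec:prelim} fixes the setting. Section~\ref{sec:exact} proves \eqref{eq:main}, and Section~\ref{sec:cert} treats dual certificates and Perles' problem. Signed sources and random noise are the subjects of Sections~\ref{sec:signed} and~\ref{sec:noise}. One topological argument is deferred to Appendix~\ref{app}.

\section{Notation and preliminaries}\label{sec:prelim}

\subsection{Notation}
Throughout, $s,d\ge1$ are integers, and $\alpha(s)$ is the number of ones in the binary expansion of $s$. The space $\M(\Omega)$ of real Radon measures carries the total variation norm $\norm{\cdot}$, and $\mu=\mu^+-\mu^-$ is the Jordan decomposition. We write $\M_s(\Omega)$ for the measures supported on at most $s$ points and $\M_s^+(\Omega)$ for the nonnegative ones among them. The push-forward of $\mu$ under $h$ is $h_\#\mu$. The polynomials on $\R^n$ of degree at most $D$ form the space $\Pi_D$.

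A \emph{design} with $N$ sensors is an operator $K$ as in \eqref{eq:K}. It \emph{identifies} a class of measures if it is injective on that class. It \emph{recovers} the class if every $\mu^\dagger$ in it is the only solution of \eqref{eq:P0}. Recovery implies identification.

\subsection{Preliminaries}
Let $\Omega\subset\R^n$ be compact. We use one of two assumptions.
\begin{enumerate}
\item[\textbf{(A1)}] $\Omega$ is covered by finitely many smooth embedded submanifolds of $\R^n$ of dimension at most $d$.
\item[\textbf{(A2)}] $\Omega$ lies in a single smooth embedded submanifold $M\subset\R^n$ of dimension $d$.
\end{enumerate}
Assumption (A1) is what we mean by a piecewise smooth domain. It includes networks and polyhedra. Compact subsets of $\R^d$ and closed manifolds satisfy (A2).

\subsubsection*{Interpolation}
At $r$ distinct points $p_1,\dots,p_r$ of $\R^n$, the elements of $\Pi_D$ attain arbitrary Taylor polynomials of order $j$ as soon as $D\ge(j+1)r-1$. To see this, choose for each $a$ affine functions $g_b$, $b\ne a$, with $g_b(p_b)=0\ne g_b(p_a)$, and multiply $\prod_{b\neq a}g_b^{j+1}$ by polynomials of degree at most $j$. We use the cases $j=0$ and $j=2$.

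\subsubsection*{Counting parameters}
Both constructions rely on the following standard fact.

\begin{lemma}\label{lem:count}
Let $\Theta$ be a finite-dimensional real vector space. Let $(A_\zeta)_{\zeta\in Z}$ be a smooth family of affine subspaces of codimension $q$, indexed by a second countable manifold $Z$ with $\dim Z<q$. Then $\bigcup_{\zeta}A_\zeta$ has Lebesgue measure zero.
\end{lemma}

\begin{proof}
The pairs $(\zeta,\theta)$ with $\theta\in A_\zeta$ form a manifold of dimension $\dim Z+\dim\Theta-q<\dim\Theta$. The union is its image under a smooth map.
\end{proof}

\section{Exact recovery with the minimal number of sensors}\label{sec:exact}

\subsection{Weighted projections}
We first show that $d+1$ generic weighted projections detect every sparse measure.

\begin{proposition}\label{prop:proj}
Assume \textup{(A1)} and let $D\ge1$. For almost every $(w_i,h_i)_{i=0}^d\in\Pi_D^{2(d+1)}$, the only $\nu\in\M_{D+1}(\Omega)$ with
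\begin{equation}\label{eq:proj}
(h_i)_\#(w_i\nu)=0\quad\text{for } i=0,\dots,d
\end{equation}
is $\nu=0$.
\end{proposition}

\begin{proof}
Suppose that $\nu=\sum_{a=1}^r c_a\delta_{p_a}$ satisfies \eqref{eq:proj}, where $1\le r\le D+1$, the points are distinct and all $c_a\neq0$. After scaling, $c_1=1$. Assign to each $p_a$ one of the submanifolds in (A1) that contains it. For a fixed assignment, the data $(p,c)$ range over a manifold of dimension at most $r(d+1)-1$.

The level sets of $h_i$ induce a partition $\mathcal Q_i$ of $\{1,\dots,r\}$. For each block $B\in\mathcal Q_i$, with least element $b$, we have
\begin{equation}\label{eq:block}
h_i(p_a)=h_i(p_b)\quad\text{for } a\in B\setminus\{b\},\qquad\sum_{a\in B}c_aw_i(p_a)=0 .
\end{equation}
These are $|B|$ linear equations for $(w_i,h_i)$. Whatever the partitions are, we thus obtain $r(d+1)$ equations in total. They are independent, because the values of all $w_i$ and $h_i$ at the $r$ points can be prescribed freely. By Lemma~\ref{lem:count}, the tuples $(w_i,h_i)_i$ that satisfy \eqref{eq:block} for some $(p,c)$ form a null set. There are only finitely many choices of $r$, of the assignment and of the partitions.
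\end{proof}

From now on, set $D=2s(d+1)$ and fix a tuple as in Proposition~\ref{prop:proj} with
\begin{equation}\label{eq:range}
w_i>0\quad\text{and}\quad0<h_i<1\qquad\text{on }\Omega .
\end{equation}
This is possible because \eqref{eq:range} defines a nonempty open set of tuples.

\begin{lemma}\label{lem:finite}
Let $T_0,\dots,T_d\subset\R$ have at most $s$ elements each, and set
\[
\Gamma=\{y\in\Omega: h_i(y)\in T_i\text{ for } i=0,\dots,d\}.
\]
If $\nu\in\M(\Omega)$ is concentrated on $\Gamma$ and satisfies \eqref{eq:proj}, then $\nu=0$.
\end{lemma}

\begin{proof}
The weighted projections of measures on $\Gamma$ lie in a space of dimension $\sum_i|T_i|\le s(d+1)$. If $\Gamma$ contained $s(d+1)+1$ points, these would therefore carry a nonzero solution of \eqref{eq:proj}, contrary to Proposition~\ref{prop:proj}. Hence $|\Gamma|\le s(d+1)$, and Proposition~\ref{prop:proj} applies to $\nu$.
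\end{proof}

\subsection{Construction of the sensors}
We measure $2s$ moments of each projection, with a common normalization:
\begin{equation}\label{eq:sensors}
k_{ij}=\frac{w_ih_i^j}{\omega}\quad(0\le i\le d,\ 0\le j<2s),\qquad\omega=\sum_{i=0}^dw_i\,(1+h_i^{2s}).
\end{equation}
The choice of $\omega$ lets the objective of \eqref{eq:P0} stand in for the moments of order $2s$, which are not measured.

\begin{theorem}\label{thm:recovery}
Under \textup{(A1)}, the $2s(d+1)$ sensors \eqref{eq:sensors} recover $\M_s^+(\Omega)$. They also identify $\M_s(\Omega)$.
\end{theorem}

\begin{proof}
Let $\mu^\dagger\in\M_s^+(\Omega)$, and assume $\mu^\dagger\neq0$, the other case being trivial. List its support as $y_1,\dots,y_s$, with repetitions if necessary. Put $T_i=\{h_i(y_1),\dots,h_i(y_s)\}$ and
\[
P_i(t)=\prod_{a=1}^s\big(t-h_i(y_a)\big)^2,\qquad
\eta=1-\frac1\omega\sum_{i=0}^dw_iP_i(h_i)=\frac1\omega\sum_{i=0}^dw_i\big(1+h_i^{2s}-P_i(h_i)\big).
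\]
Since $P_i$ is monic of degree $2s$, the function $\eta$ is a linear combination of the $k_{ij}$. By \eqref{eq:range} we have $0\le P_i(h_i)<1$. Thus $0<\eta\le1$, and $\eta=1$ exactly on the set $\Gamma\supset\supp\mu^\dagger$ of Lemma~\ref{lem:finite}.

If $K\mu=K\mu^\dagger$, then
\[
\norm{\mu^\dagger}=\int\eta\de\mu^\dagger=\int\eta\de\mu\le\int\eta\de|\mu|\le\norm{\mu}.
\]
So $\mu^\dagger$ solves \eqref{eq:P0}, and every solution $\mu$ is concentrated on $\Gamma$. For such a solution let $\nu=(\mu-\mu^\dagger)/\omega$. The measure $(h_i)_\#(w_i\nu)$ is supported on $T_i$, and its moments of order less than $2s$ vanish. It is therefore zero, and Lemma~\ref{lem:finite} gives $\mu=\mu^\dagger$.

For the second claim, let $\mu,\mu'\in\M_s(\Omega)$ have the same data and set $\nu=(\mu-\mu')/\omega$. Each $(h_i)_\#(w_i\nu)$ has at most $2s$ atoms and vanishing moments of order less than $2s$, so it is zero. Now apply Proposition~\ref{prop:proj}.
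\end{proof}

\begin{example}\label{ex:gauss}
The design can be assembled from readings of the Gaussian kernel $k(x,y)=\exp(-|x-y|^2/(2\sigma^2))$ used in the experiments of \cite{HPW}. Fix $x_0\in\R^n$ and $\tau>0$, and put $t(y)=(\exp(\tau y_l/\sigma^2))_{l=1}^n$. For a multi-index $\gamma$, the function $k(x_0+\tau\gamma,y)$ is a positive multiple of $k(x_0,y)\,t(y)^\gamma$. Construct \eqref{eq:sensors} on $t(\Omega)$ and set $\rho(y)=k(x_0,y)\,\omega(t(y))$. Then each response $\rho\cdot(k_{ij}\circ t)$ is a finite linear combination of point readings, taken as close to $x_0$ as we wish. By Theorem~\ref{thm:recovery}, these $2s(d+1)$ combinations recover $\M_s^+(\Omega)$ if the objective in \eqref{eq:P0} is the weighted norm $\norm{\rho\mu}$.
\end{example}

\subsection{Optimality}
The matching lower bound is the van Kampen--Flores argument \cite[Chapter~5]{Mat}; cf.\ \cite{Bogatyi} for regular maps. We give the proof because we need it for nonnegative measures.

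\begin{theorem}\label{thm:optimal}
There is a compact $d$-dimensional polyhedron $\Omega$ on which no design with fewer than $2s(d+1)$ sensors identifies $\M_s^+(\Omega)$. Consequently, \eqref{eq:main} holds.
\end{theorem}

\begin{proof}
Split the coordinates of $\R^{3(d+1)}$ into $d+1$ triples. Let $F$ be the set of probability vectors with at most one nonzero entry in each triple. It is a finite union of $d$-simplices.

For $x\in\R^2$, let $\phi(x)\in\R^3$ arise from $(x_1,x_2,0)$ by subtracting the median from each entry. The map $\phi$ is continuous and odd, and it vanishes only at $0$. Moreover, $\phi(x)$ has at most one positive and at most one negative entry. Applying $\phi$ to $d+1$ pairs of coordinates gives $\psi\colon\R^{2(d+1)}\to\R^{3(d+1)}$. Let $\psi^\pm$ be the entrywise positive and negative parts of $\psi(x)$, and define
\[
\nu(x)=\norm{\psi^+}_1\,\delta_{\psi^+/\norm{\psi^+}_1}-\norm{\psi^-}_1\,\delta_{\psi^-/\norm{\psi^-}_1}\in\M(F),
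\]
omitting terms with zero coefficient. This map is odd and weak* continuous, and $\nu(x)\neq0$ for $x\neq0$.

Let $\Omega$ consist of $s$ disjoint translates of $F$. Adding one such measure for each translate gives an odd, weak* continuous map $\bar\nu\colon\R^{2s(d+1)}\to\M(\Omega)$. It vanishes only at $0$, and $\bar\nu(x)^\pm\in\M_s^+(\Omega)$. If $N<2s(d+1)$, the Borsuk--Ulam theorem provides a unit vector $x$ with $K\bar\nu(x)=0$. The distinct measures $\bar\nu(x)^+$ and $\bar\nu(x)^-$ then have the same data. Together with Theorem~\ref{thm:recovery}, we obtain $2s(d+1)\le N_{\rm id}\le N_{\rm cvx}\le2s(d+1)$.
\end{proof}

For Euclidean domains we use the following theorem of Chisholm \cite[Theorem~2]{Chisholm}: if $d$ is a power of two, a continuous $r$-regular map $\R^d\to\R^{N'}$ can exist only for $N'\ge d(r-\alpha(r))+\alpha(r)$. Take $r=2s+1$. It follows that, for such $d$,
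\begin{equation}\label{eq:chisholm}
(1,k_1,\dots,k_N)\text{ is $(2s+1)$-regular on an open $d$-ball}\quad\Longrightarrow\quad N\ge2sd-(d-1)\alpha(s).
\end{equation}

\begin{proposition}\label{prop:euclid}
Let $\Omega\subset\R^d$ have nonempty interior. Every design that recovers $\M_s^+(\Omega)$ has $N\ge s(d+1)$ sensors. If $d$ is a power of two, then $N\ge2sd-(d-1)\alpha(s)$.
\end{proposition}

\begin{proof}
Let $s$ positive atoms move in disjoint open balls. The data depend continuously and injectively on these $s(d+1)$ parameters, so invariance of domain gives the first bound.

Next, suppose that $\nu\in\M_{2s+1}(\Omega)\setminus\{0\}$ annihilates $1,k_1,\dots,k_N$. Then $\nu^+\neq\nu^-$ have the same data and the same norm, and one of them lies in $\M_s^+(\Omega)$. This contradicts recovery, so \eqref{eq:chisholm} applies.
\end{proof}

\section{Non-degenerate dual certificates}\label{sec:cert}

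The function $\eta$ in the proof of Theorem~\ref{thm:recovery} may equal one at points outside $\supp\mu^\dagger$. In this section we exclude such points and also control first and second derivatives. We assume (A2) and fix a countable atlas of $M$. All derivatives are taken in its charts.

\subsection{Quadratic sensors}
Set
\[
m=d+s+1,\qquad N=(2s+1)d+(s+1)^2,\qquad D'=3(N+s+1).
\]
For $u=(u_1,\dots,u_{2m})\in\Pi_{D'}^{2m}$, let $V(u)$ be the span of the polynomials
\begin{equation}\label{eq:quad}
u_l^2\quad(1\le l\le m),\qquad\qquad\sum_{1\le l<L/2}l^j\,u_lu_{L-l}\quad(3\le L\le2m,\ 0\le j<s).
\end{equation}
The sums with index $L$ have $\lfloor(L-1)/2\rfloor$ terms. Hence
\[
\dim V(u)\le m+2\sum_{r=1}^{m-1}\min\{s,r\}=m+2s(m-1)-s(s-1)=N.
\]

By duality, any obstruction to a certificate is a functional of the following kind that vanishes on $V(u)$.

\begin{definition}
An \emph{elementary functional} at $p\in M$ is a nonzero functional
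\[
\lambda(f)=cf(p)+\ell f(p),\qquad\ell=\partial_b+\frac12\sum_{i=1}^e\partial_{v_i}^2,
\]
where $c\in\R$, $b\in\R^d$, $0\le e\le d$, and $v_1,\dots,v_e\in\R^d$ are linearly independent. A functional is \emph{admissible} if it is a nonempty sum of elementary functionals at no more than $N+s+1$ distinct points, all but at most $s$ of which are positive multiples of Dirac measures.
\end{definition}

Each admissible functional defines a quadratic form whose rank exceeds a fixed fraction of its number of parameters.

\begin{lemma}\label{lem:form}
Up to positive multiples, the admissible functionals are covered by countably many smooth families with the following properties. For each family there is an integer $R\geq1$ such that the family has fewer than $(d+1)R$ parameters, and its members $\Lambda$ satisfy
\[
\Lambda(fg)=z(f)^\top J\,z(g)\qquad\text{for all } f,g\in\Pi_{D'}.
\]
Here $z\colon\Pi_{D'}\to\R^R$ is linear and onto, and $J$ is symmetric and invertible with at most $s$ negative eigenvalues. Both depend smoothly on the parameters.
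\end{lemma}

\begin{proof}
Consider one elementary summand. If $\ell=0$, take $z(f)=f(p)$ and $J=(c)$. This block has size one and $d+1$ parameters. If $\ell\neq0$, the product rule shows that we may take
\[
z(f)=\big(f(p),\ell f(p),\partial_{v_1}f(p),\dots,\partial_{v_e}f(p)\big),\qquad J=\begin{pmatrix}c&1\\1&0\end{pmatrix}\oplus\operatorname{Id}_e .
\]
This block has size $e+2$, is invertible, and has exactly one negative eigenvalue. It has $(e+2)d+1<(d+1)(e+2)$ parameters. The components of $z$ are linearly independent functionals of the $2$-jet at $p$: either $e=0$ and $b\neq0$, or $\ell$ has a nonzero second-order part.

Now take the direct sum of the blocks. At most $s$ of them have a negative eigenvalue, and $z$ is onto by interpolation. A family is specified by the number of summands and, for each summand, by a chart, the value of $e$, whether $\ell=0$, and in that case the sign of $c$. The number of parameters is less than $(d+1)R$ unless $\ell=0$ for every summand. In this last case we remove one parameter by scaling the first coefficient to $\pm1$.
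\end{proof}

The next proposition is the key step. Its first part uses the antidiagonal argument of \cite{CMW,Chen}.

\begin{proposition}\label{prop:generic}
For almost every $u\in\Pi_{D'}^{2m}$, no admissible functional vanishes on $V(u)$.
\end{proposition}

\begin{proof}
Let $\Lambda$ belong to one of the families in Lemma~\ref{lem:form} and vanish on $V(u)$. Write $z_l=z(u_l)$ and $\langle x,x'\rangle=x^\top Jx'$. This form is positive definite on a subspace of codimension at most $s$. Hence every \emph{isotropic} subspace, that is, one on which the form vanishes identically, has dimension at most $s$.

We first claim that
\begin{equation}\label{eq:orth}
\langle z_l,z_i\rangle=0\qquad\text{whenever } l+i\le2m.
\end{equation}
For $l=i$ this follows from $\Lambda(u_l^2)=0$. If \eqref{eq:orth} fails, let $L$ be the least value of $l+i$ for which it does. By \eqref{eq:quad}, the nonzero vector $(\langle z_l,z_{L-l}\rangle)_{l<L/2}$ lies in the kernel of a Vandermonde matrix with $s$ rows. It therefore has at least $s+1$ nonzero entries, say at $l_0<\dots<l_s<L/2$. By minimality of $L$, the matrix $(\langle z_{l_a},z_{L-l_b}\rangle)_{a,b=0}^s$ is triangular, and its diagonal entries are nonzero. So $z_{l_0},\dots,z_{l_s}$ are linearly independent. Their span is isotropic, since $l_a+l_b<L$. This is a contradiction, and \eqref{eq:orth} follows.

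Next, set $E_0=\{0\}$ and $E_l=\spn\{z_1,\dots,z_l\}$, and let
\[
I=\{l\le m: z_l\notin E_{l-1}\}.
\]
By \eqref{eq:orth}, $E_m$ is isotropic, so $|I|=\dim E_m\le s$. We treat the linearly independent vectors $\zeta_l=z_l$, $l\in I$, as $|I|R$ further parameters. They determine $E_0,\dots,E_m$. By \eqref{eq:orth}, the tuple $u$ satisfies
\begin{equation}\label{eq:affine}
\begin{aligned}
&z(u_l)=\zeta_l&&\text{for } l\in I,\\
&z(u_l)\in E_{l-1}\quad\text{and}\quad z(u_{2m+1-l})\in E_{l-1}^\perp&&\text{for } l\in\{1,\dots,m\}\setminus I,
\end{aligned}
\end{equation}
where $\perp$ refers to $\langle\cdot,\cdot\rangle$. Since $J$ is invertible, the codimensions of $E_{l-1}$ and $E_{l-1}^\perp$ add up to $R$. Thus each $l\le m$ contributes exactly $R$ affine conditions. They are all independent, because $z$ is onto and no polynomial $u_i$ occurs twice in \eqref{eq:affine}.

For a fixed family and a fixed set $I$, the conditions \eqref{eq:affine} therefore define a smooth family of affine subspaces of $\Pi_{D'}^{2m}$ of codimension $mR$. The number of its parameters is less than
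\[
(d+1)R+sR=mR .
\]
Lemma~\ref{lem:count} and a countable union complete the proof.
\end{proof}

\subsection{Certificates and Fisher information}
Fix $u$ as in Proposition~\ref{prop:generic} and write $V=V(u)$. The function $\omega_0=\sum_{l\le m}u_l^2\in V$ is positive on $M$. Indeed, every product in \eqref{eq:quad} has a factor $u_l$ with $l\le m$, so $\omega_0(p)=0$ would make $\delta_p$ vanish on $V$. As sensors we take $N$ functions that span $V/\omega_0$.

For a source with amplitudes $q_a$ and positions $y_a$, let $G'$ be the Jacobian of the map $(q_a,y_a)_a\mapsto K\sum_aq_a\delta_{y_a}$, with positions varying in $M$. As in \cite{HPW}, the Fisher information matrix for a positive definite noise covariance $\Sigma_0$ is $\mathcal I_0=G'^\top\Sigma_0^{-1}G'$.

\begin{theorem}\label{thm:certificate}
Under \textup{(A2)}, this design with $N=(2s+1)d+(s+1)^2$ sensors recovers $\M_s^+(\Omega)$. Moreover, for every nonzero $\mu^\dagger\in\M_s^+(\Omega)$ with support $S$:
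\begin{enumerate}
\item[\textup{(i)}] the Fisher information matrix $\mathcal I_0$ is invertible;
\item[\textup{(ii)}] there are $\theta>0$ and $\eta\in\spn\{k_1,\dots,k_N\}$ with $\eta=1$ on $S$ and
\[
0\le\eta(y)\le1-\theta\dist(y,S)^2\qquad\text{for all } y\in\Omega .
\]
\end{enumerate}
\end{theorem}

\begin{proof}
Let $W$ be the space of linear combinations of values and first derivatives at the points of $S$. Each nonzero element of $W$ is admissible and so does not vanish on $V$. Hence the functions in $V$ attain arbitrary $1$-jets on $S$, and so do those in $V/\omega_0$. As the amplitudes are nonzero, $G'$ is injective. This proves (i).

For (ii) we may assume $\Omega\neq S$. Let $V_S\subset V$ be the subspace of functions that vanish on $S$ together with their first derivatives. In the dual of $V_S$, let $C$ be the closure of the set of functionals
\[
f\mapsto f(y)/\dist(y,S)^2,\qquad y\in\Omega\setminus S .
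\]
By Taylor's formula, $C$ is compact, and each of its remaining elements has the form $f\mapsto\frac12\partial_v^2f(p)$ with $p\in S$ and $v\neq0$.

Suppose that $0$ lies in the convex hull of $C$. By Carath\'eodory's theorem, a convex combination $\Lambda_0$ of at most $N+1$ functionals of these two types vanishes on $V_S$. Then $\Lambda_0$ agrees on $V$ with some $\Lambda_1\in W$. At each $p\in S$, the second-order part of $\Lambda_0$ is given by a positive semidefinite matrix, so it can be written as $\frac12\sum_i\partial_{v_i}^2$ with linearly independent $v_i$. Furthermore, $\Lambda_0-\Lambda_1$ contains a Dirac mass outside $S$ or a second-order term, and is therefore nonzero. It is thus admissible and vanishes on $V$, contrary to Proposition~\ref{prop:generic}.

Consequently, $C$ can be strictly separated from $0$. This gives $f\in V_S$ with $f\ge\dist(\cdot,S)^2$ on $\Omega$. Since $1\in V/\omega_0$, the function $\eta=1-tf/\omega_0$ satisfies (ii) for small $t>0$.

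Finally, as in the proof of Theorem~\ref{thm:recovery}, (ii) shows that $\mu^\dagger$ solves \eqref{eq:P0} and that every solution is supported on $S$. By (i), the solution is unique.
\end{proof}

\begin{remark}
Property (ii) implies the non-degeneracy inequality of \cite{HPW} for some value of its parameter. We do not claim that $\eta$ is the certificate of minimal norm, which is required for the support stability results of \cite{DP,HPW}.
\end{remark}

\subsection{Neighborly embeddings}
Let $\delta(M,s)$ be the least dimension of a Euclidean space that admits a smooth $s$-neighborly embedding of $M$. Among $d$-manifolds it is smallest for $M=\R^d$. This minimum is the quantity studied in \cite{KW}, while \cite{Vas} considers the worst manifold.

\begin{corollary}\label{cor:perles}
Let $M$ be $\R^d$ or a closed $d$-manifold. Then
\[
\delta(M,s)\le(2s+1)d+s(s+2).
\]
If $d$ is a power of two, then $\delta(M,s)\ge2sd-(d-1)\alpha(s)$. For all $s$ and $d$, some closed connected $d$-manifold has $\delta(M,s)\ge s(2d+1-\alpha(d))-1$. In both cases,
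\[
\delta(M,s)=(2+o(1))\,sd\qquad\text{as } s\to\infty\text{ and } s/d\to0 .
\]
\end{corollary}

\begin{proof}
If $M$ is closed, embed it in some $\R^n$ and take $\Omega=M$. If $M=\R^d$, let $\Omega$ be a closed ball and pass to its interior at the end. Extend the constant $1$ to a basis of $V/\omega_0$. The other basis functions define a map $\Phi$ into a space of dimension at most $N-1=(2s+1)d+s(s+2)$. By Theorem~\ref{thm:certificate} for a single atom, $\Phi$ is an injective immersion on the compact set $\Omega$, hence an embedding. For any set $S$ of $s$ points, $1-\eta$ is a nonnegative affine function of $\Phi$ that vanishes exactly on $S$. This proves the upper bound.

Conversely, let $\Phi$ be any $s$-neighborly embedding. Suppose that a measure $\nu\neq0$ with at most $2s+1$ atoms annihilates $(1,\Phi)$. Both $\nu^+$ and $\nu^-$ are nonzero, and we may assume that $\nu^-$ has at most $s$ atoms. Enlarge $\supp\nu^-$ to $s$ points outside $\supp\nu^+$. The corresponding supporting function has positive integral against $\nu$, a contradiction. So $(1,\Phi)$ is $(2s+1)$-regular, and in particular it identifies nonnegative measures with at most $s$ atoms. The lower bounds follow from \eqref{eq:chisholm} and Proposition~\ref{prop:manifold}.
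\end{proof}

\section{Signed sources}\label{sec:signed}

Let $\Omega=[0,1]^d$ and $0<\Delta\le1$. Denote by $\M_{s,\Delta}$ the measures in $\M_s(\Omega)$ whose atoms of opposite sign are at distance at least $\Delta$. Atoms of equal sign may be arbitrarily close.

We use two facts about $\ell^1$ minimization in $\R^L$ under linear constraints.
\begin{itemize}
\item Some matrix with $O(r\log(e+L/r))$ rows makes every $r$-sparse vector the unique minimizer for its data \cite[Chapter~9]{FR}.
\item If every $2r$-sparse vector is a minimizer for its data, then the matrix has at least $r\log(L/(4r))/\log9$ rows \cite[Theorem~10.11]{FR}.
\end{itemize}

\begin{theorem}\label{thm:signed}
Let $s\ge2$. The least number $N$ of sensors in a design that recovers $\M_{s,\Delta}$ satisfies
\[
c_0\,s\log\big(e+\Delta^{-d}/s\big)\le N\le C_d\,s\log\big(e+\Delta^{-d}/s\big),
\]
where $c_0>0$ is absolute and $C_d$ depends only on $d$. The upper bound is attained by smooth sensors.
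\end{theorem}

\begin{proof}
The grid $\Omega\cap\Delta\mathbb Z^d$ has at least $\Delta^{-d}$ points, and all $s$-sparse measures on it belong to $\M_{s,\Delta}$. The second fact with $r=\lfloor s/2\rfloor$, combined with $N\ge s$ from Proposition~\ref{prop:euclid}, gives the lower bound.

For the upper bound, choose a smooth tensor product partition of unity $\varphi_1,\dots,\varphi_L\ge0$ on $\Omega$ with $L=O_d(\Delta^{-d})$. We require that all supports have diameter less than $\Delta$ and that at most $2^d$ of the functions are nonzero at any point. Set $r=2^ds$, and let $A$ be a matrix as in the first fact. With $w_i,h_i$ from Section~\ref{sec:exact}, we use the sensors
\[
\sum_{l=1}^LA_{jl}\varphi_l\quad(\text{each row } j\text{ of } A),\qquad\sum_{l=1}^L\varphi_lw_i\,(l+h_i)^j\quad(0\le i\le d,\ 0\le j<3r).
\]
Their number is of the stated order. Let $\mu^\dagger\in\M_{s,\Delta}$, and let $\mu$ have the same data and satisfy $\norm\mu\le\norm{\mu^\dagger}$.

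The first group of sensors determines the signs. Put $x_l=\int\varphi_l\de\mu$ and $x_l^\dagger=\int\varphi_l\de\mu^\dagger$. Then $Ax=Ax^\dagger$, and $x^\dagger$ is $r$-sparse. Each $\varphi_l\mu^\dagger$ has a single sign, so
\[
\norm{x}_1\le\sum_l\norm{\varphi_l\mu}=\norm{\mu}\le\norm{\mu^\dagger}=\norm{x^\dagger}_1 .
\]
Hence $x=x^\dagger$ and $\norm{\varphi_l\mu}=|x_l^\dagger|$ for all $l$. Thus $\varphi_l\mu$ vanishes if $x_l^\dagger=0$ and has the sign of $x_l^\dagger$ otherwise.

The second group determines the positions. Fix $i$ and consider the measure
\[
\tau=\sum_l(l+h_i)_\#(w_i\varphi_l\mu)
\]
on $\R$, together with its analogue $\tau^\dagger$ for $\mu^\dagger$. Their moments of order less than $3r$ agree. The $l$th summand lives in $(l,l+1)$, and the support $T$ of $\tau^\dagger$ has at most $r$ points. Choose a polynomial $P$ of degree less than $r$, with integer roots only, that has the sign of $x_l^\dagger$ on $(l,l+1)$ whenever $x^\dagger_l\neq0$. Then $P\tau\ge0$ and
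\[
\int P(t)\prod_{t'\in T}(t-t')^2\de\tau(t)=\int P(t)\prod_{t'\in T}(t-t')^2\de\tau^\dagger(t)=0 .
\]
So $\tau$ is supported on $T$, and comparing moments gives $\tau=\tau^\dagger$.

Restricting to $(l,l+1)$, we see that $\varphi_l(\mu-\mu^\dagger)$ satisfies \eqref{eq:proj}. Since $\varphi_l\mu$ has a single sign, it must be concentrated on the set $\Gamma$ associated with $T_i=h_i(\supp\mu^\dagger)$. Lemma~\ref{lem:finite} yields $\varphi_l\mu=\varphi_l\mu^\dagger$. Summing over $l$ gives $\mu=\mu^\dagger$.
\end{proof}

\section{Inverse problems with random noise}\label{sec:noise}

We return to the statistical model of \cite{HPW}. The data are $K\mu^\dagger+\varepsilon$ with $\varepsilon\sim\mathcal N(0,\Sigma_0/p)$, where $p>0$ is the precision. For fixed $\beta_0>0$, let $\mathfrak M(\varepsilon)$ be the set of minimizers over $\M(\Omega)$ of
\[
\frac12\norm{K\mu-K\mu^\dagger-\varepsilon}_{\Sigma_0^{-1}}^2+\frac{\beta_0}{\sqrt p}\norm{\mu}.
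\]
For $\mu^\dagger\ge0$, the worst-case mean-squared error is
\[
\MSE_p(\mu^\dagger)=\mathbb E\sup_{\mu\in\mathfrak M(\varepsilon)}\HK(\mu^+,\mu^\dagger+\mu^-)^2;
\]
see \cite[Appendix~A.2]{HPW} for measurability. The Hellinger--Kantorovich distance $\HK$ metrizes weak* convergence of nonnegative measures on $\Omega$, and $\HK(\mu_1,\mu_2)^2\le\norm{\mu_1}+\norm{\mu_2}$; see \cite{LMS}. The next result shows that $2s(d+1)$ is also the threshold for consistent estimation. No source condition has to be assumed.

\begin{corollary}
For the design of Theorem~\ref{thm:recovery} and every $B>0$,
\[
\lim_{p\to\infty}\ \sup\big\{\MSE_p(\mu^\dagger):\mu^\dagger\in\M_s^+(\Omega),\ \norm{\mu^\dagger}\le B\big\}=0 .
\]
On the domain of Theorem~\ref{thm:optimal}, no estimator based on fewer sensors is consistent on this class.
\end{corollary}

\begin{proof}
The class is weak* compact, so it suffices to consider $p_j\to\infty$ and $\mu_j^\dagger\rightharpoonup^*\mu^\dagger$ within it. Write $\varepsilon=\xi/\sqrt{p_j}$ with $\xi\sim\mathcal N(0,\Sigma_0)$. Fix $\xi$, and let $\mu_j$ be any corresponding minimizers. Comparing their objective values with those of $\mu_j^\dagger$ gives
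\[
\norm{\mu_j}\le\norm{\mu_j^\dagger}+\frac{\norm{\xi}_{\Sigma_0^{-1}}^2}{2\beta_0\sqrt{p_j}}\qquad\text{and}\qquad K(\mu_j-\mu_j^\dagger)\to0 .
\]
Since $\norm{\mu_j^\dagger}\to\norm{\mu^\dagger}$, every weak* cluster point of $(\mu_j)$ solves \eqref{eq:P0}. Hence $\mu_j\rightharpoonup^*\mu^\dagger$ and $2\norm{\mu_j^-}=\norm{\mu_j}-\mu_j(\Omega)\to0$. The error therefore tends to zero for each $\xi$, and the norm bound allows dominated convergence. The last statement follows from Theorem~\ref{thm:optimal} after scaling the two indistinguishable measures.
\end{proof}

\section{Conclusion}
On $d$-dimensional domains, total variation minimization recovers all nonnegative sources with $s$ atoms from $2s(d+1)$ sensors, and no method needs fewer in the worst case. For $1\ll s\ll d$, non-degenerate certificates and invertible Fisher information come at no extra cost to leading order.

Three questions remain open here. The exact count for a cube is not determined by Proposition~\ref{prop:euclid}. The term $s^2$ in Theorem~\ref{thm:certificate} leaves the constant in Perles' problem undecided when $s$ is comparable to or larger than $d$. Finally, our response functions are designed freely, or assembled from several readings as in Example~\ref{ex:gauss}. We do not know whether the same counts can be reached by single point readings of a prescribed physical kernel.

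\appendix
\section{A lower bound on closed manifolds}\label{app}

The following bound was used in Corollary~\ref{cor:perles}. As in \cite{Chisholm,Vas}, the obstruction is a dual Stiefel--Whitney class $\bar w_j$; see \cite{MS} for background. Cohomology is taken with coefficients in $\mathbb Z/2$.

\begin{proposition}\label{prop:manifold}
There is a closed connected $d$-manifold $M$ such that every design that identifies $\M_s^+(M)$ has $N\ge s(2d+1-\alpha(d))$ sensors.
\end{proposition}

\begin{proof}
Let $M_0$ be the product of the spaces $\mathbb{RP}^{2^t}$, where $2^t$ runs through the terms of the binary expansion of $d$. The total dual class of $\mathbb{RP}^{2^t}$ is $(1+x)^{2^t-1}$, where $x$ generates the cohomology ring. So the highest nonzero dual class of $M_0$ has degree $j=d-\alpha(d)$. As $j<d$, this class remains nonzero after an open ball is removed. Let $M$ be the connected sum of $s$ copies of $M_0$. It contains disjoint compact copies $B_1,\dots,B_s$ of the punctured manifold.

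Over $X=B_1\times\dots\times B_s$, consider the bundle $\xi$ with fiber $\bigoplus_a(T_{x_a}M\oplus\R)$. Its rank is $r=s(d+1)$, and $\bar w_{sj}(\xi)\neq0$ by the K\"unneth formula. Fix a Riemannian metric on $M$ and a small $\epsilon>0$. To a unit vector $(v_a,t_a)_a$ in the fiber over $(x_a)_a$, assign the measure
\[
\nu=\sum_{a=1}^s\Big[(|v_a|+t_a)_+\,\delta_{\exp_{x_a}(\epsilon v_a)}-(|v_a|-t_a)_+\,\delta_{\exp_{x_a}(-\epsilon v_a)}\Big].
\]
This assignment is weak* continuous and odd on each fiber. Moreover, $\nu\neq0$ and $\nu^\pm\in\M_s^+(M)$. If $K$ identifies $\M_s^+(M)$, then $K\nu\neq0$, and we obtain an odd map from the sphere bundle of $\xi$ to $S^{N-1}$.

Let $\kappa$ be the first Stiefel--Whitney class of the tautological line bundle on the projectivization of $\xi$. The odd map shows that $\kappa$ is pulled back from $\mathbb{RP}^{N-1}$, so $\kappa^N=0$. By the projective bundle theorem, $1,\kappa,\dots,\kappa^{r-1}$ form a basis over $H^*(X)$, and $\sum_iw_i(\xi)\kappa^{r-i}=0$. It follows that the coefficient of $\kappa^{r-1}$ in $\kappa^{r-1+sj}$ is $\bar w_{sj}(\xi)\neq0$. Hence $N\ge r+sj=s(2d+1-\alpha(d))$.
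\end{proof}

\end{document}
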